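\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\wk}[1]{|#1|_{\mathrm w}}

\title{Linear stability of solitary water waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
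\maketitle

\begin{abstract}
We linearize the two-dimensional Euler equations about a solitary gravity wave on a shear flow. The flow either has constant vorticity or is monotone with a shear that increases toward the bed. For waves of any amplitude that satisfy the Taylor sign condition, we show that perturbations decay exponentially in a weighted energy norm, apart from finitely many modes. For waves of small amplitude, we show that the only such modes are changes of position and speed. These waves are therefore linearly asymptotically stable, and they are spectrally stable in the unweighted energy space.
\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}

An incompressible inviscid fluid of unit density occupies the region $-d<y<\eta$ above a flat bed and is subject to gravity $g$. Its upper boundary is a free surface at constant pressure, without surface tension. A solitary wave is a solution $(u,v,P,\eta)$ of the Euler equations that is steady in a frame moving with speed $c$ and tends to a shear flow $u=U(y)$, $v=0$, $\eta=0$ as $x\to\pm\infty$. We take $U\in C^\infty[-d,0]$. Following Wheeler \cite{wheeler}, we assume $\sup u<c$ and define the Froude number by
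\[
\frac1{F^2}=g\int_{-d}^0\frac{dy}{(c-U(y))^2}.
\]
Let $c_*>\max U$ be the unique speed for which $F=1$.

Our solitary waves are nontrivial and smooth. They have $F>1$, that is $c>c_*$, and they approach the shear flow exponentially with all derivatives. For classical solutions these properties are automatic. The inequality $F>1$ was proved for waves of elevation in \cite{wheeler} and in general in \cite{klw}, and it implies exponential decay \cite{hur:sym}.

The inequality $F>1$ suggests that a solitary wave outruns small disturbances and so is stable. We prove this at the linear level. The shear flow must itself be stable, and we assume that
\begin{equation}\label{hyp}
\text{either } U''\equiv0,\qquad\text{or } U''\text{ has no zeros and } U'U''\le0 .
\end{equation}
This covers constant vorticity and the usual parabolic and logarithmic profiles of open-channel flow. There is no restriction on the strength of the current, and the wave may travel with it or against it. We also assume the Taylor sign condition
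\begin{equation}\label{taylor}
\fg:=-P_y>0\quad\text{on } y=\eta(x),
\end{equation}
the standard condition for well-posedness. It always holds at small amplitude.

Let $X=(\dot u,\dot v,\zeta)$ be an infinitesimal perturbation of $(u,v,\eta)$. For $a\ge0$, let $\cH_a$ be the space of such perturbations with finite norm
\begin{equation}\label{norm}
\|X\|_a^2=\iint e^{2ax}\big(|\dot u|^2+|\dot v|^2+q\,|\dot u_y-\dot v_x|^2\big)\,dx\,dy+\int e^{2ax}|\zeta|^2\,dx .
\end{equation}
Here $q=(U(s)-U(0))/U''(s)\ge0$, where $s$ is the asymptotic height of the streamline through $(x,y)$. When $U''\equiv0$ we consider perturbations that preserve the constant vorticity, and we omit the term containing $q$. For small $a$, the linearized Euler equations in the moving frame generate a strongly continuous semigroup $e^{t\cL}$ on $\cH_a$ (Lemma~\ref{lem:semi}).

\begin{theorem}\label{thm:any}
Consider a solitary wave of any amplitude satisfying \eqref{hyp} and \eqref{taylor}, and let $a>0$ be sufficiently small. The spectrum of $\cL$ on $\cH_a$ in $\re\lambda\ge0$ consists of finitely many isolated eigenvalues of finite algebraic multiplicity. If $\Pi$ is the associated spectral projection, there are $b,C>0$ such that
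\[
\|e^{t\cL}(1-\Pi)X\|_a\le Ce^{-bt}\|X\|_a\qquad\text{for }t\ge0 .
\]
The spectrum in $\re\lambda>0$ is the same on $\cH_a$ as on the unweighted space $\cH_0$.
\end{theorem}

Two modes cannot decay. If $X_1$ is the derivative of the wave with respect to $x$, and $X_2$ is its derivative with respect to $c$ at fixed $U$, then $\cL X_1=0$ and $\cL X_2=-X_1$. At small amplitude there are no others.

\begin{theorem}\label{thm:small}
Assume \eqref{hyp}. There are constants $\beta,\nu,b,\eps_0>0$, depending only on $g$, $d$ and $U$, with the following property. For $0<\eps<\eps_0$ there is a solitary wave with
\[
c=c_*+\beta\eps^2,\qquad \eta=\frac{3\eps^2}{2\nu}\sech^2\frac{\eps x}2+O(\eps^3).
\]
Let $a=\eps/2$. For every $X\in\cH_a$ there are constants $\alpha_1,\alpha_2$ such that
\[
\big\|e^{t\cL}X-(\alpha_1-\alpha_2t)X_1-\alpha_2X_2\big\|_a\le C_\eps e^{-b\eps^3t}\|X\|_a\qquad\text{for }t\ge0 .
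\]
Moreover, the spectrum of $\cL$ on $\cH_0$ lies on the imaginary axis.
\end{theorem}

Both theorems concern the linearized equations. We do not prove nonlinear stability, and we do not locate the finitely many eigenvalues of Theorem~\ref{thm:any} at large amplitude.

\subsection{Historical discussion}

\paragraph{Irrotational waves.}
Without surface tension, solitary waves are saddle points of infinite index for the energy at fixed momentum. The variational arguments available for capillary-gravity waves \cite{mielke,buffoni} therefore do not apply. Pego and Weinstein \cite{pw} used the weight $e^{ax}$ to prove asymptotic stability for the Korteweg--de Vries (KdV) equation. Pego and Sun \cite{ps} carried this idea over to the Euler equations and proved linear asymptotic stability of small irrotational solitary waves. Theirs is the closest earlier result, and Theorem~\ref{thm:small} with $U\equiv0$ is a version of it. Rousset and Sun \cite{rs} treated transverse perturbations of the same waves. Some restriction on the amplitude is to be expected, since steep waves lose stability at the first maximum of the energy; see the computations of Tanaka \cite{tanaka} and the analysis of Lin \cite{lin}.

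\paragraph{Waves with vorticity.}
Small solitary waves on a general shear flow were constructed in \cite{ter,hur:exact,gw}, and large ones in \cite{wheeler:large}. The stability theorems for rotational solitary waves that we know of require surface tension, together with constant or localized vorticity \cite{gw:const,vww}. To our knowledge, Theorem~\ref{thm:small} is the first stability theorem for solitary gravity waves with vorticity.

The stability of the shear flow itself was studied by Yih \cite{yih}, Hur and Lin \cite{hl}, and Liu and Zeng \cite{lz}. By \cite{lz}, a strictly monotone flow is spectrally stable if $U'U''\le0$. It is unstable if it has a nondegenerate inflection point, or if $U'U''>0$ at the surface or the bed. So among generic strictly monotone flows, \eqref{hyp} selects exactly the stable ones. Some such assumption is unavoidable: a growing mode of the shear flow, cut off and placed far from the crest, is an approximate growing solution for any solitary wave.

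\subsection{Method of proof}

Vorticity brings two difficulties. The linearized problem no longer reduces to equations on the surface, and the shear flow has continuous spectrum with critical layers.

\paragraph{A system of conservation laws.}
In streamline coordinates we write the linearized equations as $X_t=\partial_x\cA X$, where $\cA$ is a \emph{bounded} operator. The norm \eqref{norm} is modeled on Arnold's energy--Casimir functional \cite{arnold}, taken in the frame of the surface current. With this choice the terms of order one cancel, and a direct energy estimate controls all short waves.

\paragraph{Group velocity.}
At bounded wavenumbers we use a compactness argument of the kind introduced by Mourre \cite{mourre}. It only requires that the eigenmodes of the shear flow have group velocity below $c$. We deduce this from $F>1$ and a form of Howard's identity \cite{howard}, and no analysis of the singular modes is needed.

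\paragraph{Long waves.}
At small amplitude one branch of long waves remains. As in \cite{ps}, we compare it with the KdV equation and use the spectral theorem of \cite{pw}.

\subsection{Outline}
Section~\ref{sec:prelim} sets up the linearized problem, and Section~\ref{sec:energy} contains the energy estimate. Section~\ref{sec:shear} treats the shear flow. We prove Theorem~\ref{thm:any} in Section~\ref{sec:any}. In Section~\ref{sec:exist} we construct the small waves with the estimates we need, and in Section~\ref{sec:small} we prove Theorem~\ref{thm:small}.

\section{Preliminaries}\label{sec:prelim}

After a Galilean transformation we may assume $U(0)=0$. In the second case of \eqref{hyp}, the function $q=U/U''$ is then smooth, and $q>0$ and $U'\ne0$ on $[-d,0)$. In the first case we set $q=0$.

Write the streamline with asymptotic height $s$ as $y=s+w(x,s)$, where $(x,s)\in\Omega=\R\times(-d,0)$. From now on $\nabla=(\partial_x,\partial_s)$. Double integrals are over $\Omega$, and single integrals in $x$ of functions on $\Omega$ are over $s=0$. With
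\[
J=1+w_s,\qquad V=(U(s)-c)/J,
\]
we have $u-c=V$, $v=Vw_x$, $u_y-v_x=U'(s)$ and $\fg=g+V(Vw_x)_x$. Let
\[
\cW=\{\theta\in H^1(\Omega):\theta=0\text{ on }s=-d\},\qquad \|\theta\|_\cW=\|\nabla\theta\|_{L^2}.
\]
The steady problem is the height equation of \cite[Section~2]{wheeler}. With $s$ as the vertical variable, it reads
\begin{equation}\label{steady}
\iint(c-U)^2\big(\nabla w-\mathbf N(\nabla w)\big)\cdot\nabla\theta=g\int w\theta\,dx\qquad\text{for all }\theta\in\cW,
\end{equation}
where
\[
\mathbf N(\nabla w)=\Big(\frac{w_xw_s}{1+w_s},\ \frac{w_x^2+(3+2w_s)w_s^2}{2(1+w_s)^2}\Big).
\]

\paragraph{The linearized equations.}
Let $\chi$ be the stream function of the perturbation. Thus $(\dot u,\dot v)=(\chi_y,-\chi_x)$ in physical variables, and $\chi=0$ on the bed. In the variables $(x,s)$, put
\[
G=\begin{pmatrix}J&-w_x\\-w_x&(1+w_x^2)/J\end{pmatrix},\qquad
\omega=\nabla\cdot(G\nabla\chi),\qquad \kappa=(G\nabla\chi)_2\big|_{s=0}.
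\]
Then $\omega=J(\dot u_y-\dot v_x)$ and $\kappa=\dot u+\dot v\eta_x$. The pressure perturbation on the surface is $\fg\zeta$. We linearize the vorticity equation, the tangential momentum equation on the surface, and the kinematic condition. The result is
\begin{equation}\label{lin}
\begin{aligned}
\omega_t&=(-V\omega+U''\chi)_x&&\text{in }\Omega,\\
\kappa_t&=(-V\kappa+U'\chi-\fg\zeta)_x&&\text{on }s=0,\\
\zeta_t&=(-V\zeta-\chi)_x&&\text{on }s=0.
\end{aligned}
\end{equation}
These equations are equivalent to the linearized Euler equations, since they determine the pressure.

We merge $\omega$ and $\kappa$ into one antilinear functional $\ell\in\cW^*$:
\begin{equation}\label{ell}
\langle\ell,\theta\rangle=\iint G\nabla\chi\cdot\nabla\bar\theta=\int\kappa\bar\theta\,dx-\iint\omega\bar\theta .
\end{equation}
The first equality defines an isomorphism $S:\ell\mapsto\chi$ from $\cW^*$ to $\cW$. Let $\cH$ be the Hilbert space of pairs $X=(\ell,\zeta)\in\cW^*\times L^2(\R)$ such that $\ell$ acts on $C_c^\infty(\Omega)$ as a function $-\omega$ and
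\[
\|X\|^2:=\|\ell\|_{\cW^*}^2+\iint q|\omega|^2+g\int|\zeta|^2\,dx<\infty .
\]
If $U''\equiv0$ we require $\omega=0$. Put $\cH^j=\{X:\partial_x^iX\in\cH\text{ for }i\le j\}$.

A smooth function $h(x,s)$ that is bounded with bounded gradient acts on $\cH$ by multiplication, with $h(\cdot,0)$ acting on $\zeta$. We have $U\omega\in L^2$, because $U^2\le Cq$ in the second case of \eqref{hyp}. Cutting $\theta$ off near $s=0$ and using $U(0)=0$, we find
\begin{equation}\label{Uell}
\langle\ell,U\theta\rangle=-\iint U\omega\bar\theta\qquad\text{for }\theta\in\cW .
\end{equation}
Define bounded operators $\cC:\cW\to\cH$ and $\cD:\cH\to\cH$ by
\[
\cC\psi=\Big(\theta\mapsto\iint U'(\psi\bar\theta)_s,\ -\psi(\cdot,0)\Big),\qquad
\cD X=\Big(\theta\mapsto\int\fg\zeta\bar\theta\,dx,\ 0\Big).
\]
The vorticity of $\cC\psi$ is $U''\psi$. The operator $\cC$ commutes with $\partial_x$ and with functions of $x$. System \eqref{lin} becomes
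\[
X_t=\partial_x\cA X,\qquad \cA X=-VX-\cD X+\cC S\ell .
\]

\paragraph{Weights.}
We use weights $e^m$ with $m(x)=ax+L\arctan x$ and $L\ge0$. Let $\mathbf i=(1,0)$, and let $S^m\ell$ be the solution $\chi\in\cW$ of
\begin{equation}\label{Sm}
\iint G(\nabla\chi-m'\chi\mathbf i)\cdot(\nabla\bar\theta+m'\bar\theta\mathbf i)=\langle\ell,\theta\rangle\qquad\text{for all }\theta\in\cW .
\end{equation}
For $L=0$ and $|a|\le a_1$, with $a_1$ small, this problem is coercive by Poincar\'e's inequality. The case $L>0$ follows by conjugating with the bounded function $e^{L\arctan x}$. We always take $|a|\le a_1$. If $X$ solves \eqref{lin}, then $e^mX$ evolves under
\[
\cL^m=(\partial_x-m')\cA^m,\qquad \cA^mX=-VX-\cD X+\cC S^m\ell .
\]
When $L=0$ we write $S^a$, $\cA^a$, $\cL^a$. The norm \eqref{norm} is equivalent to $\|e^{ax}X\|$, so $\cL$ on $\cH_a$ is represented by $\cL^a$ on $\cH$. A subscript $\infty$ denotes the corresponding objects for the shear flow $w=0$, with the same $c$. We put $\cB=\cA^a-\cA^a_\infty$.

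\begin{lemma}\label{lem:comm}
The following hold for operators from $\cW^*$ to $\cW$.
\begin{enumerate}
\item[(a)] $S^m$ and its iterated commutators with $\partial_x$ are bounded.
\item[(b)] $\partial_x(S^m-S)$ is bounded, with norm at most $C|a|$ if $L=0$.
\item[(c)] For smooth $\vartheta(x)$, the operators $[S^a,\vartheta]$ and $\partial_x[S^a,\vartheta]$ have norm at most $C\|\vartheta'\|_{C^1}$.
\end{enumerate}
\begin{proof}
Part (a) follows by taking difference quotients in \eqref{Sm}. For (b) and (c), put $\chi=S^m\ell$. The functions $(S^m-S)\ell$ and $[S^a,\vartheta]\ell$ solve problems of the form \eqref{Sm} with a right-hand side
\[
\theta\mapsto\iint\chi\,\mathbf b_1\cdot\nabla\bar\theta+(\mathbf b_2\cdot\nabla\chi+b_3\chi)\bar\theta .
\]
Every coefficient contains a factor $m'$ in the first case and $\vartheta'$ in the second. The $x$-derivative of this functional again lies in $\cW^*$: differentiate $\chi\mathbf b_1$ in the first term, and move the derivative onto $\theta$ in the others. Now apply (a).
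\end{proof}
\end{lemma}

\section{Energy estimate}\label{sec:energy}

In this section $\chi=S\ell$. By \eqref{taylor}, the form
\[
\cE(\tilde X,X)=\langle\tilde\ell,\chi\rangle+\iint q\tilde\omega\bar\omega+\int\fg\tilde\zeta\bar\zeta\,dx
\]
is an equivalent inner product on $\cH$. We have $\cE(X,X)=\int E(x)\,dx$, where
\[
E=\int_{-d}^0\big(G\nabla\chi\cdot\nabla\bar\chi+q|\omega|^2\big)\,ds+\fg|\zeta|^2 .
\]
Lower-order terms will be measured by
\[
\wk X=\|\chi\|_{L^2(\Omega)}+\|\chi(\cdot,0)\|_{L^2}+\|U\omega\|_{\cW^*}+\|\zeta\|_{H^{-1/2}} .
\]
Let $\Theta_K$ be the Fourier projection onto horizontal wavenumbers $|k|\le K$.

\begin{lemma}\label{lem:weak}
\begin{enumerate}
\item[(a)] $|\cE(\cC\psi,X)|\le C\|\psi\|_\cW\wk X$.
\item[(b)] If $h(x)$ is smooth and bounded with bounded derivatives, then
\[
\wk{hX}\le C_h\big(\|\Theta_KX\|+K^{-1/2}\|X\|\big)\qquad\text{for }K\ge1 .
\]
\item[(c)] If $X_n\rightharpoonup0$ and all $X_n$ are supported in one bounded $x$-interval, then $\wk{X_n}\to0$.
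\end{enumerate}
\begin{proof}
Part (a) follows from the trace theorem and the formula
\[
\cE(\cC\psi,X)=\int U'\psi\bar\chi\,dx-\iint U''\psi\bar\chi+\iint U\psi\bar\omega-\int\fg\psi\bar\zeta\,dx .
\]

For (b), write $(1-\Theta_K)X=\partial_xZ$ with $\|Z\|\le\|X\|/K$. Then $h\partial_xZ=\partial_x(hZ)-h'Z$. By Lemma~\ref{lem:comm}(a), the components of $h\partial_xZ$ satisfy
\[
\|\chi\|_{L^2}+\|U\omega\|_{\cW^*}+\|\zeta\|_{H^{-1}}\le C\|X\|/K .
\]
Interpolate with $\|h\partial_xZ\|\le C\|X\|$, using $\|\chi(\cdot,0)\|_{L^2}^2\le2\|\chi\|_{L^2}\|\chi_s\|_{L^2}$.

Part (c) is Rellich's theorem. The functions $\chi_n$ have uniformly small tails because $S^{\pm a_1}$ are bounded.
\end{proof}
\end{lemma}

Put $c_0=\inf(c-u)>0$ and $\rho(x)=\max_s(|\nabla w|+|\nabla^2w|+|\nabla^3w|)$.

\begin{lemma}\label{lem:garding}
For $a\ge0$ and $X\in\cH^1$,
\begin{equation}\label{garding}
\re\cE(\cL^mX,X)\le\int(C_0\rho-c_0m')E\,dx+C_m\|X\|\wk X .
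\end{equation}
Here $C_0$ is independent of $m$, and $C_m\le Ca$ if $L=0$. The estimate also holds for $w=0$. Its constants are uniform for small $w$ and $c$ near $c_*$.
\begin{proof}
Split
\begin{equation}\label{split}
\cL^mX=\partial_x\cA X-m'\cA^mX+\cC\partial_x(S^m-S)\ell .
\end{equation}
By Lemmas~\ref{lem:comm}(b) and \ref{lem:weak}(a), the third term contributes at most $C_m\|X\|\wk X$.

The second term equals $m'VX+m'\cD X-\cC(m'S^m\ell)$. The last two pieces again contribute at most $C_m\|X\|\wk X$. Since $V\le-c_0$,
\[
\re\cE(m'VX,X)\le-c_0\int m'E\,dx+\re\iint\bar\chi\,G\nabla\chi\cdot\nabla(m'V),
\]
and the last integral obeys the same bound.

For the first term, the three parts of $\cE$ give
\begin{align*}
\re\cE(\partial_x\cA X,X)
&=\re\Big(\langle\ell,V\chi_x\rangle-\iint U'(\chi\bar\chi_x)_s+\int\fg\zeta\bar\chi_x\,dx\Big)\\
&\quad+\re\iint U\chi_x\bar\omega-\frac12\iint qV_x|\omega|^2\\
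&\quad-\re\int\fg\chi_x\bar\zeta\,dx+\frac12\int(\fg_xV-\fg V_x)|\zeta|^2\,dx .
\end{align*}
The integral containing $U'$ has zero real part, and the two terms containing $\zeta$ and $\chi_x$ cancel. Write $V=U+W$, where $W=-c+(c-U)w_s/J$. By \eqref{Uell}, $\re\langle\ell,U\chi_x\rangle$ cancels $\re\iint U\chi_x\bar\omega$. Finally,
\[
\re\langle\ell,W\chi_x\rangle=-\frac12\iint(WG)_x\nabla\chi\cdot\nabla\bar\chi+\re\iint\bar\chi_x\,G\nabla\chi\cdot\nabla W .
\]
All the remaining coefficients are $O(\rho)$, which proves \eqref{garding}.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:semi}
For $a\ge0$, the closure of $\cL^a$, initially defined on $\cH^1$, generates a strongly continuous semigroup on $\cH$.
\begin{proof}
By \eqref{garding}, $\re\cE(\cL^aX,X)\le C\cE(X,X)$. By the Lumer--Phillips theorem, it suffices to solve $(\lambda-\cL^a)X=\Phi$ in $\cH^1$ for one large $\lambda$ and every $\Phi\in\cH^1$.

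Integration by parts gives $\re\cE(\partial_x^2X,X)\le C\|X\|^2$. Hence $\cL^a+\delta\partial_x^2$ on $\cH^2$ satisfies the same upper bound as $\cL^a$, uniformly for $0<\delta\le1$. It is a lower-order perturbation of $\delta\partial_x^2$, so $\lambda-\cL^a-\delta\partial_x^2$ is invertible for $\lambda>C$, with inverse of size $O((\lambda-C)^{-1})$. The commutator $[\partial_x,\cL^a]$ is bounded from $\cH^1$ to $\cH$. Differentiating the equation, we therefore bound the solutions in $\cH^1$ uniformly in $\delta$, once $\lambda$ is large. A weak limit as $\delta\to0$ is the required solution.
\end{proof}
\end{lemma}

We write $\cL^a$ also for the closure. The a priori estimates below are proved on $\cH^1$ and extend to the domain of the closure by density.

\section{The shear flow}\label{sec:shear}

Let $\mathsf W=\{\theta\in H^1(-d,0):\theta(-d)=0\}$. For small $|\im z|$, define $\chi=S(z)\ell\in\mathsf W$ by
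\[
\int_{-d}^0(\chi'\bar\theta'+z^2\chi\bar\theta)\,ds=\langle\ell,\theta\rangle\qquad\text{for all }\theta\in\mathsf W .
\]
The Fourier transform in $x$ decomposes $\cH$ into copies of a space $\mathsf H$ of pairs $(\ell,\zeta)\in\mathsf W^*\times\mathbb C$. At wavenumber $k$ the norm is
\[
\|X\|_k^2=\int_{-d}^0\big(|\chi'|^2+k^2|\chi|^2+q|\omega|^2\big)\,ds+g|\zeta|^2,\qquad\chi=S(k)\ell .
\]
These norms depend continuously on $k$ and are uniformly equivalent for bounded $k$. With $z=k+ia$, the operator $\cL^a_\infty$ has symbol
\[
iz\big(c-M(z)\big),\qquad M(z)X=UX+\cD X-\cC S(z)\ell ,
\]
where now $\fg=g$. The family $M(z)$ is analytic and even in $z$. The operator $M(z)-U$ is compact, because $\cC$ factors through the compact map $\chi\mapsto(\chi,\chi(0))\in L^2\times\mathbb C$.

For real $k$, \eqref{Uell} gives
\[
(M(k)X,\tilde X)_k=\int_{-d}^0\Big(qU\omega\bar{\tilde\omega}-U(\omega\bar{\tilde\chi}+\chi\bar{\tilde\omega})-U'(\chi\bar{\tilde\chi})'\Big)ds+g\big(\zeta\bar{\tilde\chi}(0)+\chi(0)\bar{\tilde\zeta}\big).
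\]
Thus $M(k)$ is self-adjoint, and its essential spectrum lies in the range of $U$. Its spectrum consists of the phase speeds of the shear flow. Group velocities are described by $\Gamma(k)=M(k)+kM'(k)$, and $\Gamma(k)-U$ is compact.

\begin{lemma}\label{lem:group}
Let $k\in\R$ and $M(k)X=\sigma X$ with $X\ne0$. Then $\sigma\le c_*$. If $k\ne0$, then $(\Gamma(k)X,X)_k<c_*\|X\|_k^2$.
\begin{proof}
The function $\dot\chi=\partial_kS(k)\ell$ satisfies $\int(\dot\chi'\bar\theta'+k^2\dot\chi\bar\theta)=-2k\int\chi\bar\theta$, and $M'(k)X=-\cC\dot\chi$. By \eqref{Uell},
\[
(M'(k)X,X)_k=-\int_{-d}^0\big(U'(\dot\chi\bar\chi)'+U\dot\chi\bar\omega\big)\,ds+g\dot\chi(0)\bar\zeta
\]
is the complex conjugate of the first component of $M(k)X$ applied to $\dot\chi$. It therefore equals $\sigma\overline{\langle\ell,\dot\chi\rangle}=-2k\sigma\|\chi\|_{L^2}^2$. Hence
\begin{equation}\label{group}
(\Gamma(k)X,X)_k=\sigma\big(\|X\|_k^2-2k^2\|\chi\|_{L^2}^2\big).
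\end{equation}
This settles the case $0\le\sigma\le\max U$. If $\sigma<0$ and $U''\equiv0$, then $\chi''=k^2\chi$ and $\chi(-d)=0$. In that case $|\chi'|\ge|k\chi|$, and \eqref{group} is nonpositive.

In the remaining cases $\sigma\ne0$, and the eigenvalue equation reads
\[
(U-\sigma)\omega=U''\chi,\quad \chi''=k^2\chi+\omega,\quad \chi(0)=\sigma\zeta,\quad \sigma\chi'(0)=g\zeta-U'(0)\chi(0).
\]
The first equation shows that $\omega$ is bounded near $s=0$. So $\omega\in L^2$ and $\chi\in H^2$. If $U=\sigma$ at some point, then $U'\ne0$ and $U''\ne0$ there, and $\omega\in L^2$ forces $\chi$ to vanish at that point. By Hardy's inequality, $\varphi=\chi/(\sigma-U)\in H^1$ in all cases. Put
\[
p=(\sigma-U)^2\varphi'=(\sigma-U)\chi'+U'\chi .
\]
Then $p'=k^2(\sigma-U)^2\varphi$, $p(0)=g\zeta$ and $\varphi(0)=\zeta$. Also $p\bar\varphi=0$ at $s=-d$. Integrating $(p\bar\varphi)'$ gives
\begin{equation}\label{howard}
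g|\zeta|^2=\int_{-d}^0(\sigma-U)^2|\varphi'|^2\,ds+k^2\|\chi\|_{L^2}^2 .
\end{equation}
Thus $\|X\|_k^2\ge2k^2\|\chi\|_{L^2}^2$, and \eqref{group} is nonpositive if $\sigma<0$.

If $\sigma>\max U$, then \eqref{howard} shows that $\zeta\ne0$. With the Cauchy--Schwarz inequality it gives $g\int(\sigma-U)^{-2}\,ds\ge1$, strictly if $k\ne0$. So $\sigma\le c_*$, strictly if $k\ne0$, and \eqref{group} finishes the proof.
\end{proof}
\end{lemma}

Next we describe the fastest long waves. For $\sigma>\max U$, let $\varphi(s;z,\sigma)$ solve
\[
((\sigma-U)^2\varphi')'=z^2(\sigma-U)^2\varphi,\qquad\varphi(-d)=0,\quad\varphi(0)=1,
\]
and put
\[
n(z,\sigma)=\int_{-d}^0(\sigma-U)^2(\varphi'^2+z^2\varphi^2)\,ds .
\]
By the computation above, $\sigma$ is an eigenvalue of $M(z)$ exactly when $n(z,\sigma)=g$. The eigenvector has $\chi=(\sigma-U)\varphi$ and $\zeta=1$.

At $(z,\sigma)=(0,c_*)$ we have $\varphi=\varphi_0$, where $\varphi_0'=g(c_*-U)^{-2}$, and $n=g$. Since $\varphi$ is a stationary point of the integral defining $n$,
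\begin{equation}\label{n}
n(z,\sigma)=g+n_1(\sigma-c_*)+n_2z^2+O(|\sigma-c_*|^2+|z|^4),
\end{equation}
where $n_1=2\int(c_*-U)\varphi_0'^2\,ds$ and $n_2=\int(c_*-U)^2\varphi_0^2\,ds$. Define $\beta=n_2/n_1>0$.

The number $c_*$ is thus a simple isolated eigenvalue at the top of the spectrum of $M(0)$. For small $z$ it continues to an eigenvalue
\[
\sigma_+(z)=c_*-\beta z^2+O(z^4),
\]
with spectral projection $\pi(z)X=(Y^*(z)X)Y(z)$. The eigenvector $Y(z)$ and the functional $Y^*(z)$ are analytic and even in $z$, and the $\zeta$-component of $Y(z)$ is $1$. We write $Y_0=Y(0)$ and $Y_0^*=Y^*(0)$.

When $c=c_*+\beta\eps^2$, this branch contributes the symbol
\[
\lambda_+(z)=iz(c-\sigma_+(z))=\lambda_0(z)+O(z^5),\qquad\lambda_0(z)=i\beta z(\eps^2+z^2).
\]
The error is purely imaginary for real $z$, so its real part is $O(a|z|^4)$. Also $\re\lambda_0=-\beta a(\eps^2-a^2+3k^2)$. Hence, for small $\delta$ and $\eps$,
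\begin{equation}\label{branch}
\re\lambda_+(z)\le-2\beta a|z|^2\qquad\text{for }|k|\le\delta,\quad0<a\le\eps/2 .
\end{equation}
The same bound holds for $\lambda_0$ and all $k$.

\begin{lemma}\label{lem:mourre}
In each of the following two situations there are $a_0,\gamma,C>0$ such that
\begin{equation}\label{mourre}
\|X\|_k\le\frac Ca\big\|\big(\lambda-iz(c-M(z))\big)X\big\|_k\qquad\text{for }0<a\le a_0,\quad\re\lambda\ge-\gamma a .
\end{equation}
\begin{enumerate}
\item[(a)] $(k,c)$ ranges over a compact subset of $\{c\ge c_*\}\setminus\{(0,c_*)\}$.
\item[(b)] $|k|\le\delta$ with $\delta$ small, $c_*\le c\le c_*+1$, and $\pi(z)X=0$.
\end{enumerate}
\begin{proof}
We use the expansion
\begin{equation}\label{expand}
\lambda-iz(c-M(z))=\lambda-ik(c-M(k))+a(c-\Gamma(k))+O(a^2).
\end{equation}
Suppose (a) fails. Then there are $a_j\to0$, $(k_j,c_j)\to(k,c)$, numbers $\lambda_j$ with $\re\lambda_j\ge-o(a_j)$, and unit vectors $Z_j$ on which \eqref{expand} is $o(a_j)$. Take the real part of the inner product with $Z_j$. Since $M(k_j)$ is self-adjoint, we obtain $\re\lambda_j=O(a_j)$ and
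\begin{equation}\label{contra}
\limsup\re((c-\Gamma(k))Z_j,Z_j)_k\le0 .
\end{equation}
If $k=0$ this is impossible, because $\Gamma(0)=M(0)\le c_*<c$.

If $k\ne0$, then $(M(k_j)-\sigma_j)Z_j\to0$ for the real numbers $\sigma_j=c_j-\im\lambda_j/k_j$, which must be bounded. Along a subsequence $Z_j\rightharpoonup Z$, where $Z$ is zero or an eigenvector of $M(k)$. For the weakly null sequence $Z_j-Z$, the components $\chi$ and $\zeta$ tend to zero in $L^2$ and $\mathbb C$. So
\[
\re((c-U)(Z_j-Z),Z_j-Z)_k\ge(c-\max U)\|Z_j-Z\|_k^2-o(1).
\]
Since $\Gamma(k)-U$ is compact, the left-hand side of \eqref{contra} is at least
\[
((c-\Gamma(k))Z,Z)_k+(c-\max U)(1-\|Z\|_k^2).
\]
This is positive by Lemma~\ref{lem:group}, a contradiction.

For (b), we may replace $M$ by $\tilde M=M-\sigma_+\pi$, which agrees with $M$ on $X$. For real $k$ it is self-adjoint, and the spectrum of $\tilde M(0)$ lies strictly below $c_*$. Hence the real part of $c-\tilde M(k)-k\tilde M'(k)$ is uniformly positive for small $k$. The estimate follows from the real part of \eqref{expand}, written for $\tilde M$.
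\end{proof}
\end{lemma}

\begin{lemma}\label{lem:below}
The operator $\lambda-\cL^a_\infty$ is bounded below in each of the following cases.
\begin{enumerate}
\item[(a)] $a=0$ and $\re\lambda>0$.
\item[(b)] $c>c_*$ is fixed, $a>0$ is small, and $\re\lambda\ge-\gamma a$, where $\gamma>0$ depends on $c$.
\item[(c)] $c=c_*+\beta\eps^2$ with $\eps$ small, $0<a\le\eps/2$, and $\re\lambda>0$.
\end{enumerate}
\begin{proof}
Case (a) follows from \eqref{garding} with $w=0$ and $m=0$. By \eqref{garding} and Lemma~\ref{lem:weak}(b), there is $K_0$, independent of $a$, such that
\[
\re\cE(\cL^a_\infty X,X)\le-\tfrac12c_0a\,\cE(X,X)\qquad\text{if }\Theta_{K_0}X=0 .
\]
This handles $|k|\ge K_0$. For $|k|\le K_0$, use Lemma~\ref{lem:mourre}(a) in case (b). In case (c), use both parts of that lemma together with \eqref{branch}.
\end{proof}
\end{lemma}

\section{Waves of arbitrary amplitude}\label{sec:any}

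\begin{lemma}\label{lem:fred}
Let $0\le b\le c_0a$, and suppose that $\lambda-\cL^a_\infty$ is bounded below whenever $\re\lambda>-b$. Then the spectrum of $\cL^a$ in $\re\lambda>-b$ consists of isolated eigenvalues of finite algebraic multiplicity. For each $\tau>0$, the resolvent exists and is uniformly bounded for $\re\lambda\ge-b+\tau$ and large $|\lambda|$.
\begin{proof}
Choose $L$ so that $c_0L/(1+x^2)\ge C_0\rho$, and put $h=e^{L\arctan x}$. Applying \eqref{garding} to $hX$, we find for $\re\lambda\ge-b+\tau$ that
\begin{equation}\label{ap1}
\|X\|\le C\big(\|(\lambda-\cL^a)X\|+\wk{hX}\big).
\end{equation}
By Lemma~\ref{lem:weak}(b), there is then $K$ such that
\begin{equation}\label{ap2}
\|X\|\le C\big(\|(\lambda-\cL^a)X\|+\|\Theta_KX\|\big).
\end{equation}
The operator $\Theta_K\cL^a$ is bounded, so $|\lambda|\|\Theta_KX\|\le\|(\lambda-\cL^a)X\|+C\|X\|$. With \eqref{ap2} this gives $\|X\|\le C\|(\lambda-\cL^a)X\|$ for large $|\lambda|$.

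Now fix $\lambda$. We claim that $\lambda-\cL^a$ has closed range and finite-dimensional kernel. Otherwise there are unit vectors $Z_j\rightharpoonup0$ in $\cH$, belonging to $\cH^1$, with $(\lambda-\cL^a)Z_j\to0$. Let $\vartheta_r=\vartheta(x/r)$, where $\vartheta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. By Lemma~\ref{lem:comm}(c), $\|[\cL^a,\vartheta_r]\|\le C/r$. Then \eqref{ap1} and Lemma~\ref{lem:weak}(c) give
\[
\limsup_j\|\vartheta_rZ_j\|\le C/r .
\]

For $Z=(1-\vartheta_r)Z_j$ we use the identity
\[
(\lambda-\cL^a_\infty)\Theta_KZ=\Theta_K\big((\lambda-\cL^a)Z+(\partial_x-a)\cB Z\big).
\]
With the hypothesis and \eqref{ap2}, it gives $\|Z\|\le C(\|(\lambda-\cL^a)Z\|+\|\cB Z\|)$.

Moreover, $\|\cB(1-\vartheta_r)\|\to0$ as $r\to\infty$. This is clear for the terms containing $V$ and $\fg$. The remaining term involves $(S^a-S^a_\infty)\ell$, which solves \eqref{Sm} with the right-hand side
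\begin{equation}\label{diffS}
\theta\mapsto-\iint(G-I)(\nabla\chi-a\chi\mathbf i)\cdot(\nabla\bar\theta+a\bar\theta\mathbf i),\qquad\chi=S^a_\infty\ell .
\end{equation}
Here $G-I$ decays at infinity, and $\vartheta_{r/2}S^a_\infty(1-\vartheta_r)=O(1/r)$ by Lemma~\ref{lem:comm}(c).

Taking $r$ large and then $j$ large, we contradict $\|Z_j\|=1$. So $\lambda-\cL^a$ is semi-Fredholm throughout $\re\lambda>-b$. It is invertible for large real $\lambda$ by Lemma~\ref{lem:semi}. It therefore has index zero, and it is invertible except at isolated eigenvalues of finite multiplicity \cite[Section~IV.5]{kato}. The lower bound for large $|\lambda|$ now gives the resolvent bound.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:indep}
Let $0<a_2<a_1$, and suppose that the hypothesis of Lemma~\ref{lem:fred} holds with $b=0$ for all $a\in[0,a_2]$. Then the spectrum of $\cL^a$ in $\re\lambda>0$ is the same for all these $a$.
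\begin{proof}
This is the argument of Aguilar and Combes \cite{ac}. By \eqref{split} and Lemma~\ref{lem:comm}(b), $\cL^a-\cL^0$ is bounded and analytic in $a$ on a complex neighborhood of $[0,a_2]$. For real $\tau$ we have $\cL^{a+i\tau}=e^{i\tau x}\cL^ae^{-i\tau x}$.

By Lemma~\ref{lem:fred}, the eigenvalues near a given point of $\re\lambda>0$ are locally the roots of a polynomial whose coefficients are analytic in $a$. These coefficients do not depend on $\im a$, so they are constant. The multiplicity of each point is thus locally constant on $[0,a_2]$, and hence constant.
\end{proof}
\end{lemma}

We will use the Gearhart--Pr\"uss theorem \cite{pruss}. It states that if the generator of a semigroup on a Hilbert space has a uniformly bounded resolvent on $\re\lambda\ge-b$, then the semigroup is $O(e^{-bt})$.

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Since $F>1$, Lemma~\ref{lem:below}(b) applies for all small $a>0$. By Lemma~\ref{lem:fred}, there is $b>0$ such that the spectrum in $\re\lambda\ge-b$ consists of finitely many eigenvalues of finite multiplicity. After decreasing $b$, all of them have $\re\lambda\ge0$. On $\ker\Pi$ the resolvent is then analytic and bounded for $\re\lambda\ge-b$, and the Gearhart--Pr\"uss theorem gives the decay. The last statement follows from Lemmas~\ref{lem:below}(a,b) and \ref{lem:indep}.
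\end{proof}

\section{Small-amplitude waves}\label{sec:exist}

The small waves of \cite{ter,hur:exact,gw} are usually parametrized with the vorticity function held fixed. We need to hold $U$ fixed, so we give a short construction. It uses the scaling method of Friesecke and Pego \cite{fp}. Put
\[
c=c_*+\beta\eps^2,\qquad\xi=\eps x,\qquad Q(\xi)=\tfrac32\sech^2\tfrac\xi2,\qquad
\nu=\frac3{2n_2}\int_{-d}^0(c_*-U)^2\varphi_0'^3\,ds>0,
\]
so that $Q''=Q-Q^2$. Let $\cX$ be the space of real pairs $\mathbf p=(p_1,p_2)(\xi,s)$ with $\cosh(3\xi/4)\,\mathbf p\in H^8(\Omega)$, where $p_1$ is odd and $p_2$ is even in $\xi$.

\begin{lemma}\label{lem:exist}
For small $\eps$, \eqref{steady} has an even solution with $\nabla w=\eps^2\mathbf p(\eps x,s)$ and
\begin{equation}\label{profile}
\mathbf p=(0,\nu^{-1}Q\varphi_0')+O(\eps)\qquad\text{in }\cX .
\end{equation}
Each such solution lies on a smooth family parametrized by $c$, with $\nabla\partial_cw\in\cX$ in the scaled variables.
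\begin{proof}
Replace $\mathbf N(\nabla w)$ in \eqref{steady} by a given $\mathbf h$, and let $\cG_c\mathbf h=\nabla w$. At a complex wavenumber $z$, the solution is
\[
\hat w=\hat w_D+\frac{\varphi}{n(z,c)-g}\int_{-d}^0(c-U)^2(\hat h_2\varphi'-iz\hat h_1\varphi)\,ds .
\]
Here $\varphi=\varphi(s;z,c)$, and $\hat w_D$ solves the problem with Dirichlet conditions at both ends.

Let $|\im z|\le3\eps/4$ and $k=\re z$. For $|k|\ge\delta$ the problem is uniformly coercive, because $n(k,c)$ increases with $|k|$ and $n(\delta,c)\ge n(\delta,c_*)>g$. The Dirichlet problem is uniformly coercive for all $k$. Both yield operators that are bounded on $\cX$ uniformly in $\eps$, since higher $s$-derivatives are recovered from the equation.

For $|k|\le\delta$, \eqref{n} gives
\[
n(z,c)-g=n_2(z^2+\eps^2)+O(|z|^4+\eps^4),\qquad |z^2+\eps^2|\ge k^2+\tfrac7{16}\eps^2 .
\]
Also $(iz\varphi,\varphi')=(0,\varphi_0')+O(|z|+\eps^2)$, and $\eps^2|z|/|z^2+\eps^2|=O(\eps)$. It follows that $\eps^2\cG_c=\cG_0+O(\eps)$ in the operator norm of $\cX$, where
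\[
\cG_0\mathbf h=(0,\varphi_0')\,n_2^{-1}(1-\partial_\xi^2)^{-1}\int_{-d}^0(c_*-U)^2h_2\varphi_0'\,ds .
\]

The space $\cX$ is built on an algebra, so $\mathbf N$ acts smoothly on it near $0$. Equation \eqref{steady} becomes $\mathbf p=\eps^{-2}\cG_c\mathbf N(\eps^2\mathbf p)$. On bounded sets this is an $O(\eps)$ perturbation, in $C^2$, of
\[
\mathbf p=\cG_0\big(p_1p_2,\tfrac12(p_1^2+3p_2^2)\big).
\]
Solutions of the limit equation have the form $(0,A\varphi_0')$ with $A-A''=\nu A^2$, and we take $A=Q/\nu$. The linearization there is the identity plus a compact operator. It is injective, because the decaying solutions of $A-A''=2QA$ are multiples of the odd function $Q'$.

The contraction mapping principle now gives \eqref{profile}, and the linearization at $\mathbf p$ is invertible. With the scaling frozen, $\cG_c$ depends smoothly on $c$. The implicit function theorem then gives the family.
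\end{proof}
\end{lemma}

By elliptic regularity these solutions are smooth solitary waves, and they satisfy \eqref{taylor}. Since $\eta=\int w_s\,ds$, they have the profile stated in Theorem~\ref{thm:small}.

The lab-frame stream function on the streamline labeled $s$ equals $\int_{-d}^sU+cw$. So a variation $(\delta w,\delta c)$ within the family produces the perturbation
\[
\chi=w\,\delta c-V\delta w,\qquad\omega=-U''\delta w,\qquad\zeta=\delta w(\cdot,0).
\]
The choices $(w_x,0)$ and $(\partial_cw,1)$ give $X_1$ and $X_2$. Differentiating the family of traveling waves shows that $X_1$ and $X_2-tX_1$ solve \eqref{lin}. By Lemma~\ref{lem:exist}, $e^{\eps x/2}X_1$ and $e^{\eps x/2}X_2$ belong to $\cH^1$.

\section{Stability of small-amplitude waves}\label{sec:small}

In this section $a=\eps/2$, $Q=Q(\eps x)$, and the constants $C$ are independent of $\eps$. By \eqref{profile},
\begin{equation}\label{sizes}
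\rho\le C\eps^2,\qquad\|\cB\|\le C\eps^2,\qquad\|[\partial_x,\cA^a]\|\le C\eps^3 .
\end{equation}
For $A\in L^2(\R)$ and $Z\in\mathsf H$, the product $AZ$ belongs to $\cH$, with $\|AZ\|\le C\|A\|\|Z\|_0$.

\begin{lemma}\label{lem:B}
There is $f\in\mathsf H$, independent of $\eps$, such that for all $A\in H^1(\R)$,
\[
\|\cB(AY_0)-\eps^2QAf\|\le C\eps^2\big(\eps\|A\|+\|A'\|\big).
\]
\begin{proof}
Write $O_A$ for any term of norm at most $C(\eps\|A\|+\|A'\|)$. By \eqref{profile}, $\fg-g=O(\eps^4)$, and
\begin{align*}
V-(U-c)&=\eps^2\nu^{-1}Q(c_*-U)\varphi_0'+O(\eps^3)\quad\text{in }C^1,\\
G-I&=\eps^2\nu^{-1}Q\varphi_0'\operatorname{diag}(1,-1)+O(\eps^3).
\end{align*}
For fixed $\ell_0\in\mathsf W^*$, substitute $AS(0)\ell_0$ into \eqref{Sm}. The residual is $O_A$, so
\begin{equation}\label{slow}
S^a(A\ell_0)=AS(0)\ell_0+O_A,
\end{equation}
and the same holds for $S^a_\infty$.

Let $\ell_0$ be the first component of $Y_0$, and put $\chi_0=S(0)\ell_0$. By \eqref{slow}, the functional \eqref{diffS} for $\ell=A\ell_0$ equals $\eps^2QA\ell_1+\eps^2O_A$, where $\langle\ell_1,\theta\rangle=\nu^{-1}\int\varphi_0'\chi_0'\bar\theta'\,ds$. Applying \eqref{slow} once more, with $QA$ and $\ell_1$, we get
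\[
(S^a-S^a_\infty)(A\ell_0)=\eps^2QA\,S(0)\ell_1+\eps^2O_A .
\]
The lemma follows with $f=\cC S(0)\ell_1-\nu^{-1}(c_*-U)\varphi_0'Y_0$.
\end{proof}
\end{lemma}

Put $\mu=-Y_0^*f/\beta$, and define
\[
\partial=\partial_\xi-\tfrac12,\qquad\cK_0=\partial(1-\partial^2),\qquad T(\Lambda)=(\Lambda-\cK_0)^{-1}\partial Q .
\]
These operators act on $L^2(\R)$, and $\partial Q$ means multiplication by $Q$ followed by $\partial$. The symbol of $\beta\eps^3\cK_0$ is $\lambda_0(z)$. For $\re\Lambda\ge-1/8$, the operator $(\Lambda-\cK_0)^{-1}$ is uniformly bounded. On the same half-plane, $T(\Lambda)$ is compact, depends continuously on $\Lambda$, and tends to zero in norm as $|\Lambda|\to\infty$. Fix $\delta$ as in \eqref{branch} and Lemma~\ref{lem:mourre}(b).

\begin{lemma}\label{lem:kdv}
Let $\lambda=\beta\eps^3\Lambda$ with $\re\Lambda\ge-1/8$, and let $(\lambda-\cL^a)X=\Phi$. Put
\[
\Sigma=\|X\|+\eps^{-3}\|\Phi\|,\qquad\phi=\frac{Y_0^*\Theta_\delta\Phi}{\beta\eps^3}\in L^2(\R).
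\]
For small $\eps$ there is $A\in L^2(\R)$ such that
\begin{equation}\label{reduce}
\|X-AY_0\|\le C\eps\Sigma,\qquad
\big\|(1+\mu T(\Lambda))A-(\Lambda-\cK_0)^{-1}\phi\big\|\le C\eps^{2/3}\Sigma .
\end{equation}
\begin{proof}
\emph{Short waves.} By \eqref{garding}, \eqref{sizes} and Lemma~\ref{lem:weak}(b), there is $K_0$, independent of $\eps$, such that
\begin{equation}\label{high}
\|Z\|\le C\eps^{-1}\|(\lambda-\cL^a)Z\|\qquad\text{if }\Theta_{K_0}Z=0 .
\end{equation}
Let $\vartheta(D)$ be a Fourier multiplier with $\vartheta\in C_c^\infty(-2K_0,2K_0)$ and $\vartheta=1$ on $[-K_0,K_0]$. Convolution with a Schwartz function commutes with $\cA^a$ up to an operator of norm $C\|[\partial_x,\cA^a]\|$. Since
\[
\partial_x[\cA^a,\vartheta(D)]=[\partial_x,\cA^a]\vartheta(D)+[\cA^a,\partial_x\vartheta(D)],
\]
\eqref{sizes} gives $\|[\cL^a,\vartheta(D)]\|\le C\eps^3$. Applying \eqref{high} to $Z=(1-\vartheta(D))X$, we obtain $\|(1-\Theta_{2K_0})X\|\le C\eps^2\Sigma$.

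\emph{Bounded wavenumbers.} For $|k|\le2K_0$ we use the equation
\begin{equation}\label{fourier}
\big(\lambda-iz(c-M(z))\big)\hat X=\hat\Phi+iz\,\widehat{\cB X}.
\end{equation}
On this range the right-hand side has norm at most $C\eps^2\Sigma$. By Lemma~\ref{lem:mourre}, the part of $\hat X$ with $\delta\le|k|\le2K_0$ has norm at most $C\eps\Sigma$. So does $(1-\pi(z))\hat X$ on $|k|\le\delta$.

\emph{Long waves.} Define $\hat A=Y^*(z)\hat X$ for $|k|\le\delta$, and $\hat A=0$ otherwise. We have $|z|\ge\eps/2$, so \eqref{branch} gives
\begin{equation}\label{symbol}
|\lambda-\lambda_+(z)|\ge\tfrac12\beta\eps|z|^2\quad(|k|\le\delta),\qquad
|\lambda-\lambda_0(z)|\ge\tfrac12\beta\eps|z|^2\quad(k\in\R).
\end{equation}
Applying $Y^*(z)$ to \eqref{fourier}, we find
\begin{equation}\label{Ahat}
\hat A=(\lambda-\lambda_+)^{-1}Y^*(z)\big(\hat\Phi+iz\,\widehat{\cB X}\big)\qquad\text{for }|k|\le\delta .
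\end{equation}
Hence $\|z\hat A\|\le C(\eps^{-2}\|\Phi\|+\eps\|X\|)\le C\eps\Sigma$. Since $Y(z)-Y_0=O(z^2)$, the first estimate in \eqref{reduce} follows.

That estimate and Lemma~\ref{lem:B} give $\cB X=\eps^2QAf+O(\eps^3\Sigma)$. By \eqref{symbol}, the error contributes $O(\eps\Sigma)$ to \eqref{Ahat}.

It remains to replace the multiplier $(\lambda-\lambda_+)^{-1}Y^*(z)$ by $(\lambda-\lambda_0)^{-1}Y_0^*$. It acts on $\hat\Phi$, of size $\eps^3\Sigma$, and on $iz\eps^2\widehat{QA}f$. As $\eps\le2|z|$, it suffices to bound $\eps^2|z|$ times the difference of the two multipliers. By \eqref{symbol} and $\lambda_+-\lambda_0=O(z^5)$, this product is at most
\[
C\min\big(\eps/|z|,\ |z|^2+\eps|z|\big)\le C\eps^{2/3}.
\]
Finally, we may drop the restriction $|k|\le\delta$ in the term containing $QA$, because $\eps^2|z|/|\lambda-\lambda_0|\le C\eps$ for $|k|\ge\delta$. We arrive at
\[
\hat A=(\lambda-\lambda_0)^{-1}\big(\beta\eps^3\hat\phi-\mu\beta\eps^2iz\,\widehat{QA}\big)+O(\eps^{2/3}\Sigma),
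\]
which is the second estimate in \eqref{reduce}.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:mu}
$\mu=2$.
\begin{proof}
Apply Lemma~\ref{lem:kdv} to $X=e^{ax}X_1$, with $\lambda=0$ and $\Phi=0$. The $\zeta$-component of $AY_0$ is $A$. So the first estimate in \eqref{reduce} gives $\|X\|\le C\|\zeta\|$ and $\|A-\zeta\|\le C\eps\|\zeta\|$. By \eqref{profile}, $\nu\eps^{-3}\zeta\to e^{\xi/2}Q'$ in $L^2(d\xi)$.

Letting $\eps\to0$ in the second estimate, we obtain $(1+\mu T(0))(e^{\xi/2}Q')=0$. This means that $(Q'-Q'''-\mu QQ')'=0$. Since $Q'-Q'''=2QQ'$, it follows that $\mu=2$.
\end{proof}
\end{lemma}

The limiting operator is therefore
\[
\cK=\cK_0-2\partial Q=\partial(1-\partial^2-2Q).
\]
This is the linearization of the KdV equation about its soliton of speed $1$, conjugated by the weight $e^{\xi/2}$. Pego and Weinstein \cite{pw} proved the following for every weight exponent in $(0,1/\sqrt3)$, and in particular for $1/2$. There is $b_0>0$ such that the only spectrum of $\cK$ in $\re\Lambda\ge-b_0$ is the eigenvalue $0$, which has algebraic multiplicity two. We take $b_0\le1/8$.

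\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\mathcal O=\{\re\Lambda\ge-b_0,\ |\Lambda|\ge b_0/2\}$. Since $\Lambda-\cK=(\Lambda-\cK_0)(1+2T(\Lambda))$, the operator $1+2T(\Lambda)$ is invertible on $\mathcal O$. Its inverse is uniformly bounded there, because $T(\Lambda)\to0$ at infinity. By Lemmas~\ref{lem:kdv} and \ref{lem:mu},
\begin{equation}\label{resolvent}
\big\|X-\big((\Lambda-\cK)^{-1}\phi\big)Y_0\big\|\le C\eps^{2/3}\big(\|X\|+\eps^{-3}\|\Phi\|\big)\qquad\text{for }\Lambda\in\mathcal O .
\end{equation}
For small $\eps$ this implies $\|X\|\le C\eps^{-3}\|\Phi\|$. The set $\beta\eps^3\mathcal O$ is connected and meets the resolvent set of $\cL^a$. It is therefore contained in the resolvent set, and the resolvent is bounded on it by $C\eps^{-3}$.

Let $\Pi$ be the Riesz projection of $\cL^a$ for the circle $|\lambda|=\beta\eps^3b_0/2$, and let $\Pi_\cK$ be that of $\cK$ for the eigenvalue $0$. Integrating \eqref{resolvent} around the circle gives
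\[
\big\|\Pi\Phi-(\Pi_\cK Y_0^*\Theta_\delta\Phi)Y_0\big\|\le C\eps^{2/3}\|\Phi\| .
\]
Thus $\Pi$ lies within distance less than $1$ of an operator of rank at most two. Being a projection, it has rank at most two. Its range contains the independent vectors $e^{ax}X_1$ and $e^{ax}X_2$, so it is spanned by them.

On $\ker\Pi$, the resolvent is analytic inside the circle and hence bounded on $\re\lambda\ge-\beta b_0\eps^3$. The Gearhart--Pr\"uss theorem gives the decay estimate with $b=\beta b_0$, where $\alpha_1,\alpha_2$ are the coordinates of $\Pi(e^{ax}X)$.

In particular, $\cL^{\eps/2}$ has no spectrum in $\re\lambda>0$. By Lemmas~\ref{lem:below}(a,c) and \ref{lem:indep}, neither does $\cL^0$. Since $w$ is even, the reflection $x\mapsto-x$ conjugates $\cL^0$ to $-\cL^0$. The spectrum of $\cL^0$ therefore lies on the imaginary axis.
\end{proof}

\end{document}
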